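\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ovl}[1]{\overline{#1}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\begin{abstract}
We prove that every division algebra of degree $p$ over the function
field of a $p$-adic curve is cyclic. Together with Saltman's theorem
for the other primes, this settles Albert's cyclicity problem over
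these fields.

The proof applies to curves over any complete discretely valued field
of characteristic $0$ with perfect residue field of characteristic
$p$, and for odd $p$ it allows the cyclic maximal subfield to be
prescribed at finitely many places. It rests on a study of the cyclic
presentations of wildly ramified division algebras over Henselian
fields.
\end{abstract}

\title[Cyclic subfields of wild division algebras]
{Cyclic subfields of wild division algebras over $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

A central division algebra over a field $F$ is {\it cyclic} if one of
its maximal subfields is a cyclic extension of $F$. In prime degree
this is the same as being a crossed product. Amitsur's noncrossed
products \cite{Am} need a square factor in the degree, and Albert's
question whether every division algebra of prime degree is cyclic
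remains the central problem of the subject \cite[\S1]{ABGV}. The answer
is positive in degree $2$, in degree $3$ by Wedderburn \cite{We}, and
in degree $5$ by recent work of Belmans and Van den Bergh \cite{BV}.
For larger primes it is known only over special fields.

Over local and global fields all division algebras are cyclic. Over a
Henselian field, the criterion of Hanke, Neftin and Wadsworth
\cite[Theorem 1.1]{HNW} reduces the question for tame algebras to the
residue field. Function fields of $p$-adic curves are the next natural
case. They carry noncrossed products \cite{BMT}, and yet Saltman
\cite{Sa} proved that their division algebras of prime degree
$\ell\neq p$ are cyclic. His proof analyses tame ramification on a
regular model and does not apply when $\ell=p$. For $p$-primary classes
the index was bounded in terms of the period by Parimala and Suresh
\cite{PS}, but as far as we know cyclicity in degree $p$ has remained
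open for every $p\geq 7$.

In this paper we treat the wild case. Our main result requires neither
roots of unity nor any condition on the reduction of the curve:

\begin{thm}\label{main.thm}
Let $K$ be a complete discretely valued field of characteristic $0$
whose residue field is perfect of characteristic $p>0$. Let $F$ be a
finitely generated extension of $K$ of transcendence degree one. Then
every central division algebra of degree $p$ over $F$ is cyclic.
\end{thm}

Combined with \cite{Sa}, it answers Albert's question over $p$-adic
curves:

\begin{cor}\label{main.cor}
Over the function field of a curve over a finite extension of $\Q_p$,
every division algebra of squarefree degree is cyclic.
\end{cor}

As over number fields, the cyclic subfield can be prescribed at
finitely many places, see Theorem \ref{GW.thm}. Further consequences
are given in \S\ref{conseq.sec}. Albert's question over an arbitrary
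field is not decided here.

The main difficulty is that the local algebras are not tame. At a
valuation of $F$ with residue characteristic $p$, the residue algebra
need not be separable over the residue field, and there may be a
defect. A graded division algebra associated to a wild algebra of
degree $p$ is commutative, so that the correspondence used in
\cite{HNW} is not available. Moreover, cyclic subfields found on
different parts of the curve have no reason to agree where these parts
meet.

We work with {\it slots}, that is, with elements $f$ such that
adjoining a $p$-th root of $f$ splits the algebra. By a theorem of
Albert it suffices to find one. We first construct a slot at every
point of the Berkovich curve, by Hensel's lemma in an order with
commutative reduction. We then show that at suitably chosen points any
two slots are joined by a finite chain of one-parameter families. This
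is the heart of the proof: it is a Newton iteration whose steps are
changes of cyclic presentation. Substituting functions on the curve for
the parameters interpolates between the local slots, and these can then
be glued.

Several ingredients have antecedents. The local existence statement is
a counterpart in mixed characteristic of a theorem of Albert
\cite{Al38}, and its proof starts from the quasi-symbols of Merkurjev
\cite{Me} and Vishne \cite{Vi}. Our changes of presentation are those
of Rost's chain lemma \cite{Ro}, adapted to fields without roots of
unity. The gluing follows the patching method of Harbater, Hartmann and
Krashen \cite{HHK}, in the analytic form due to Mehmeti \cite{Meh}.

\section{Slots and valued algebras}

We first fix terminology and recall the facts on valued division
algebras that we need. References for the latter are \cite{JW} and
\cite{TW}.

Theorem \ref{main.thm} is trivial for $p=2$. From now on {\it $p$ is an
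odd prime, and all fields other than residue fields have characteristic
$0$}. We write $\zeta$ for a primitive $p$-th root of unity.

\subsection{Slots and Kummer elements}\label{slots.sec}

Let $A$ be a central simple algebra of degree $p$ over a field $H$.
Call $f\in H^\times$ a {\it slot} of $A$ if every field extension of
$H$ containing a $p$-th root of $f$ splits $A$. This property depends
only on $f$ modulo $p$-th powers and is preserved by extension of
scalars. If $A$ is split, every element of $H^\times$ is a slot. For
$\chi\in H^1(H,\Z/p)$ let $(\chi,f)\in\Br(H)$ be the class of the
cyclic algebra. The following is Albert's criterion
\cite[Ch.~XI, \S4]{Al}.

\begin{lem}\label{albert.lem}
An element $f\in H^\times$ is a slot of $A$ if and only if
$[A]=(\chi,f)$ for some $\chi\in H^1(H,\Z/p)$.
\end{lem}

\begin{proof}
The ``if'' part is clear. If $f$ is a slot, then over $H(\zeta)$ the
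class of $A$ has the form $(\chi',f)$. Apply the corestriction and
divide by $[H(\zeta):H]$, which is prime to $p$.
\end{proof}

Let $D$ be a division algebra of degree $p$ over $H$. A {\it Kummer
element} is an element $z\in D\setminus H$ with $z^p\in H$. The slots
of $D$ are exactly the $p$-th powers of its Kummer elements. Put
$\tr=\frac1p\Trd$. By Newton's identities, a nonzero $z\in D$ is a
Kummer element if and only if
\begin{equation}\label{kummer.equ}
\tr(z^i)=0\qquad\text{for }1\leq i\leq p-1 .
\end{equation}

By Lemma \ref{albert.lem} and the Skolem--Noether theorem, for every
Kummer element $z$ there is a cyclic maximal subfield $E$ such that
conjugation by $z$ induces a generator of $\Gal(E/H)$. For any such $E$
and any $e\in E^\times$, the element $ze$ is again a Kummer element,
and $(ze)^p=z^pN_{E/H}(e)$. We call the passage from $z$ to $ze$ a
{\it move}.

\subsection{Henselian fields}\label{hensel.sec}

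Let $(H,v)$ be Henselian with value group $\Gamma$ and residue field
$\ovl H$ of characteristic $p$. A {\it $1$-unit} is an element with
residue $1$. The field $H$ contains the $(p-1)$-th roots of unity, and
every $1$-unit of $H$ is a norm from every finite unramified extension.

The valuation extends to $D$ by $v(d)=\frac1pv(\Nrd d)$. One has
$[\ovl D:\ovl H]\,|\Gamma_D:\Gamma|\leq p^2$, and $D$ is {\it
defectless} if equality holds. In that case its subfields are
defectless too. It is {\it totally ramified} if
$|\Gamma_D:\Gamma|=p^2$.

Suppose that $D$ is {\it inertially split}, that is, split by an
unramified extension. Then $D$ is defectless, and by \cite[\S5]{JW}
there are two possibilities:
\begin{enumerate}
\item[(I)] $D$ is inertial: $\ovl D$ is central of degree $p$ over
$\ovl H$.
\item[(II)] $[D]=(\chi,g)$ with $\chi$ unramified and
$v(g)\notin p\Gamma$. Here $\ovl D$ is a cyclic field extension of
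$\ovl H$, and $\Gamma_D=\Gamma+\Z\frac1pv(g)$.
\end{enumerate}
Every class of order $p$ in $\Br(\ovl H)$ is split by $\ovl H^{1/p}$.
In particular (I) does not occur if $\ovl H$ is perfect.

The next lemma holds for an arbitrary residue field of characteristic
$p$.

\begin{lem}\label{tame-family.lem}
Let $\chi\in H^1(H,\Z/p)$ be unramified, $g\in H^\times$, $\tau\in H$
and $2\leq j\leq p-1$. If $f=g+\tau^pg^j$ is nonzero, it is a slot of
$(\chi,g)$.
\end{lem}

\begin{proof}
Let $M$ be generated over $H$ by a $p$-th root of $f$. It suffices to
show that in $M$ the element $g$ is a $p$-th power times a $1$-unit. If
$v(g)\neq v(\tau^pg^j)$, then $f$ is a $1$-unit times $g$ or
$\tau^pg^j$, and the claim follows. Otherwise $v(g)\in p\Gamma$. After
multiplying $g$ and $f$ by a $p$-th power we may assume that $g$ and
$\tau$ are units. If $\ovl g\in\ovl H^p$ there is nothing to prove. If
not, $\ovl f=\ovl g+\ovl\tau^p\ovl g^j$ lies in $\ovl H^p(\ovl g)$ but
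not in $\ovl H^p$. Hence $\ovl g\in\ovl H^p(\ovl f)\subseteq\ovl M^p$.
\end{proof}

\subsection{Links}\label{links.sec}

Let $A$ be central simple of degree $p$ over the Henselian field $H$. A
{\it link} is a polynomial $P\in H[T]$ of one of the following three
kinds:
\begin{enumerate}
\item[(L1)] $P=f\,N_{E/H}(1+Te)$, where $[A]=(\chi,f)$, $E$ is the
cyclic field of degree $p$ defined by $\chi$, and $e\in E^\times$;
\item[(L2)] $P=f+T^pf^j$, where $[A]=(\chi,f)$ with $\chi$ unramified,
and $2\leq j\leq p-1$;
\item[(L3)] $P=f+T^pf'$, where $A$ is split and $f,f'\in H^\times$.
\end{enumerate}
A link has degree $p$, and its constant and leading coefficients are
slots of $A$. We say that it joins these two slots. Two slots are {\it
connected} if they are joined by a finite chain of links, each used in
either direction. A move from $z$ to $ze$ gives a link of kind (L1)
joining $z^p$ and $(ze)^p$. In particular, slots that agree modulo
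$p$-th powers are connected.

\section{Wild division algebras of degree $p$}

In this section $H$ is a Henselian field with residue characteristic
$p$. We prove the two local statements on which Theorem \ref{main.thm}
rests. The first makes no assumption on the value group or on the
defect.

\begin{prop}\label{exist.prop}
If $[\ovl H:\ovl H^p]\leq p$, then every central simple $H$-algebra of
degree $p$ has a slot.
\end{prop}

\begin{prop}\label{connect.prop}
Assume that $\ovl H$ is perfect and that $\Gamma$ is a dense subgroup
of $\mathbb R$. Let $A$ be a central simple $H$-algebra of degree $p$
which is split, inertially split, or a totally ramified division
algebra. Then any two slots of $A$ are connected.
\end{prop}

\subsection{Existence of slots}

\begin{proof}[Proof of Proposition \ref{exist.prop}]
We may assume that the algebra is a division algebra $D$. Let $E$ be a
maximal subfield and $N$ its Galois closure over $H$.

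Suppose first that $N/H$ is tame. Then $E/H$ is unramified, so that $D$
is inertially split. In case (II) the element $g$ is a slot. In case
(I) choose a unit $f$ with $\ovl f\notin\ovl H^p$. The residue field of
$H(f^{1/p})$ is $\ovl H^{1/p}$, which splits $\ovl D$. Hence $f$ is a
slot.

Now suppose that $N/H$ is wild. Its ramification group is a nontrivial
normal $p$-subgroup of a transitive subgroup of $S_p$. It therefore has
order $p$, and the quotient by it has order prime to $p$. Let $H'$ be
obtained by adjoining $\zeta$ to its fixed field, and put
$\Delta=\Gal(H'/H)$. The order of $\Delta$ is prime to $p$, so that
$D'=D\otimes_HH'$ is a division algebra. Let
$\eps\colon\Delta\to\Fp^\times$ be the cyclotomic character.

{\it Step 1: a symbol presentation.} Write $EH'=H'(x^{1/p})$. As this
field is Galois over $H$, there is a character
$r\colon\Delta\to\Fp^\times$ with $\sigma(x)\equiv x^{r(\sigma)}$
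modulo $p$-th powers. Moreover $D'$ is a symbol algebra $(x,y)$,
generated by $X,Y$ with $X^p=x$, $Y^p=y$ and $XY=\zeta YX$. Put
$s=\eps/r$. Since the class of $D'$ is $\Delta$-invariant,
$(x,\sigma y)=s(\sigma)(x,y)$ in $\Br(H')$. We may thus replace $y$ by
its projection to the $s$-eigenspace of $H'^\times/H'^{\times p}$.

If $r$ is trivial, then $x$ is congruent modulo $p$-th powers to an
element of $H$, which is a slot of $D'$ and hence of $D$. The same
holds for $s$ and $y$. Assume that both characters are nontrivial. As
$\Delta$ preserves the valuation, $v(x)$ and $v(y)$ are then divisible
by $p$, and we may take $x$ and $y$ to be units.

If $\ovl x$ is not a $p$-th power, the residue field of $H'(X)$ is
$\ovl{H'}^{1/p}$. Then $\ovl y$ is the residue of a norm from $H'(X)$.
Dividing $y$ by this norm and projecting again, we make $y$ a $1$-unit.
If $\ovl x$ is a $p$-th power, we scale $x$ to a $1$-unit and replace
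$(x,y)$ by $(y^{-1},x)$. In either case we arrive at
\begin{equation}\label{units.equ}
\ovl y=1,\qquad\text{and either }\ \ovl x=1\ \text{ or }\
\ovl x\notin\ovl{H'}^p .
\end{equation}

The fields $H'(X)$ and $H'(Y)$ are Galois over $H$. By the
Schur--Zassenhaus theorem the action of $\Delta$ lifts to each of them.
Representing the values of $r,s$ by integers between $1$ and $p-1$, we
have
$$
\sigma(X)=a_\sigma X^{r(\sigma)},\qquad
\sigma(Y)=b_\sigma Y^{s(\sigma)},
$$
with units $a_\sigma,b_\sigma\in H'$. Here $\ovl b_\sigma=1$, and also
$\ovl a_\sigma=1$ if $\ovl x=1$. Since $rs=\eps$, these formulas define
a semilinear action of $\Delta$ on $D'$. Its fixed algebra has degree
$p$ and becomes isomorphic to $D$ over $H'$, so it is isomorphic to
$D$. We identify the two.

{\it Step 2: a solution of \eqref{kummer.equ} in the reduction.} Let
$\cO'$ be the valuation ring of $H'$. The order
$\Lambda=\bigoplus_{0\leq i,j<p}\cO'X^iY^j$ is $\Delta$-stable, and
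$\tr\colon\Lambda\to\cO'$ is the coefficient of $1$. The reduction of
$\Lambda$ is the commutative ring
$$
\ovl\Lambda=\ovl{H'}[X]/(X^p-\ovl x)\ \otimes\ \ovl{H'}[Y]/(Y^p-1),
$$
and on it $\tr$ is the tensor product of its restrictions to the two
factors.

Put $\lambda=\sum_{a=1}^{p-1}a^{-1}Y^a\in\ovl\Lambda$. For
$b\in\Fp^\times$ the substitution $Y\mapsto Y^b$ preserves $\tr$ and
sends $\lambda$ to $b\lambda$. Hence
$\sigma(\lambda)=s(\sigma)\lambda$, and $\tr(\lambda^i)=0$ for
$1\leq i\leq p-2$. As $\lambda\equiv 1-Y$ modulo $(Y-1)^2$, we have
$\lambda^{p-1}=\sum_{a=0}^{p-1}Y^a$ and $\lambda^p=0$. Thus
\begin{equation}\label{lambda.equ}
\tr(\lambda^{p-1})=1,\qquad
\tr(\lambda^i)=0\quad\text{for all other }i\geq1 .
\end{equation}

The first factor of $\ovl\Lambda$ contains a $\Delta$-invariant unit
$\psi$ with $\tr(\psi)=0$. Indeed, if $\ovl x=1$ take
$\psi=\sum_{a=1}^{p-1}X^a$. Otherwise this factor is a purely
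inseparable field extension of $\ovl{H'}$, on which the inertia
subgroup of $\Delta$ acts trivially, and Galois descent gives a nonzero
invariant element in the kernel of $\tr$.

Put $\varphi=\psi^{-1}$. Since $\varphi^p$ is a scalar,
$\tr(\varphi^{p-1})=\varphi^p\tr(\psi)=0$. By \eqref{lambda.equ}, the
element $\lambda\varphi$ satisfies \eqref{kummer.equ}.

{\it Step 3: lifting.} Let $\tilde s\colon\Delta\to H^\times$ be the
Teichm\"uller lift of $s$. As $|\Delta|$ is a unit, we can lift
$\lambda^{p-j}\varphi^{1-j}$, for $1\leq j\leq p-1$, to an element
$d_j\in\Lambda$ with $\sigma(d_j)=\tilde s(\sigma)^{1-j}d_j$. Likewise
lift $\lambda\varphi$ to $z_0$ with
$\sigma(z_0)=\tilde s(\sigma)z_0$. Consider the equations
\eqref{kummer.equ} for $z=z_0+\sum_jc_jd_j$, in the $p-1$ unknowns
$c_j$. They hold in the reduction at $c=0$, where the Jacobian matrix
has entries
$$
i\,\tr(\lambda^{p-1+i-j})\,\tr(\varphi^{i-j})=i\,\delta_{ij}.
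$$
By Hensel's lemma there is a unique solution $z$ with all $c_j$ in the
maximal ideal of $\cO'$. The element $\tilde s(\sigma)^{-1}\sigma(z)$
is a solution of the same form, and so equals $z$. Therefore $z^{p-1}$
lies in $D$. It is a Kummer element because $z$ is one.
\end{proof}

\subsection{The inertially split case}

For the rest of this section $H$ satisfies the hypotheses of
Proposition \ref{connect.prop}. The split case follows from (L3), so we
consider a division algebra $D$. It is defectless and $\ovl D$ is
commutative.

\begin{lem}\label{first-move.lem}
Every Kummer element of $D$ can be taken by a move to one whose value
is not in $\Gamma$.
\end{lem}

\begin{proof}
Suppose $v(z)\in\Gamma$, and let $E$ be as in \S\ref{slots.sec}. Since
$z$ is a scalar multiple of a unit, conjugation by $z$ is trivial on
$\ovl E\subseteq\ovl D$. Hence $E/H$ is not unramified. It is
defectless and $\ovl H$ is perfect, so it is totally ramified. Take
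$e\in E$ with $v(e)\notin\Gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{connect.prop} for inertially
split algebras]
We are in case (II). Let $E$ be the unramified field defined by $\chi$.
Every unit of $H$ is a norm from $E$, because $\Br(\ovl H)$ has no
$p$-torsion. By Lemma \ref{first-move.lem}, any slot is connected to a
slot $f$ with $v(f)\notin p\Gamma$. Since $v(f)\in p\Gamma_D$, we have
$f\in g^jN_{E/H}(E^\times)$ for some $1\leq j\leq p-1$. As
$[D]=(j^{-1}\chi,g^j)$, a link of kind (L1) joins $g^j$ and $f$. If
$j>1$, a link of kind (L2) joins $g$ and $g^j$. So every slot is
connected to $g$.
\end{proof}

\subsection{Partners in a totally ramified algebra}

Now let $D$ be totally ramified. We write the valuation as an absolute
value, and $O(r)$ denotes an element of absolute value at most $r$. Put
$$
H'=H(\zeta),\qquad \Delta=\Gal(H'/H),\qquad D'=D\otimes_HH' .
$$
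Define $\eps(\sigma)\in\{1,\dots,p-1\}$ by
$\sigma(\zeta)=\zeta^{\eps(\sigma)}$, and let $\tilde\eps$ be the
Teichm\"uller lift of this character. By Hilbert's Theorem 90 we can
fix $\kappa\in H'^\times$ with
$\sigma(\kappa)=\tilde\eps(\sigma)\kappa$ for all $\sigma\in\Delta$.

As $|\Delta|$ is prime to $p$, the algebra $D'$ is totally ramified
over $H'$, and
$$
V:=|D^\times|/|H^\times|=|D'^\times|/|H'^\times|\cong\Fp^2 .
$$
Let $\gamma(d)\in V$ denote the class of $d\in D'^\times$. Elements of
distinct classes are orthogonal: the absolute value of a linear
combination of them is that of its unique largest term. A commutator in
$D'^\times$ has reduced norm $1$, so its residue is a $p$-th root of
unity in $\ovl{H'}$, and hence equals $1$. Applying this to the
elements of an orthogonal basis, we obtain $\theta_1<1$ such that
\begin{equation}\label{comm.equ}
|ab-ba|\leq\theta_1|a|\,|b|\qquad\text{for all }a,b\in D'.
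\end{equation}

Let $z\in D$ be a Kummer element and $L=H'(z)$. By an {\it eigenvector}
of $z$ we mean an element $w\in D'^\times$ with $zwz^{-1}=\zeta w$. The
eigenvectors form a coset $wL^\times$, and each satisfies $w^p\in H'$.
An eigenvector is a {\it partner} of $z$ if
$$
\sigma(w)\in H'^\times w^{\eps(\sigma)}\qquad
\text{for all }\sigma\in\Delta .
$$
In that case $H'(w)$ is $\Delta$-stable, and $E_w=H'(w)\cap D$ is a
cyclic maximal subfield of $D$ on which $z$ induces a generator. For
$e\in E_w^\times$ the passage from $z$ to $ze$ is a move, and $w$ is
still a partner of $ze$. Partners exist: take a suitable Kummer
generator of $EH'$, with $E$ as in \S\ref{slots.sec}.

For $0<r<1$ put $U_r=\{g\in L:|g-1|\leq r\}$. The following lemma
corrects an approximate partner.

\begin{lem}\label{average.lem}
Let $w$ be an eigenvector of $z$ such that
$\sigma(w)\in H'^\times w^{\eps(\sigma)}U_r$ for all $\sigma\in\Delta$.
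Then $wU_r$ contains a partner of $z$.
\end{lem}

\begin{proof}
Put $\sigma*w=\sigma(w)^a$, where $1\leq a<p$ and
$a\eps(\sigma)\equiv1$ modulo $p$. This defines an action of $\Delta$
on the eigenvectors modulo $H'^\times$, whose fixed points are the
partners. For $g\in L^\times$,
$$
\sigma*(wg)=(\sigma*w)\,A_\sigma(g),\qquad
A_\sigma(g)=\prod_{l=0}^{a-1}\sigma(w)^{-l}\sigma(g)\sigma(w)^l .
$$
The maps $A_\sigma$ do not depend on $w$. They define an action of
$\Delta$ on the abelian group $L^\times/H'^\times$, which preserves the
image $\ovl U$ of $U_r$. By hypothesis the coset $w\ovl U$ is
$\Delta$-stable. By Hensel's lemma $\ovl U$ is uniquely
$|\Delta|$-divisible. Thus $H^1(\Delta,\ovl U)=0$, and the coset has a
fixed point.
\end{proof}

\begin{lem}\label{perturb.lem}
Let $w$ be a partner of $z$ with $|w-1|<1$. Let $y=bz^i$ with
$b\in H^\times$ and $|\kappa y|<1$, and put
$\eta=\max(|w-1|,|\kappa y|,|\zeta-1|)$. Then $z$ has a partner
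$$
w_1=w+\kappa y+O(\eta|\kappa y|).
$$
\end{lem}

\begin{proof}
The eigenvector $w'=w(1+\kappa y)$ has the required form, and
$\sigma(w')=\sigma(w)(1+\tilde\eps(\sigma)\kappa y)$. Conjugation by
$w$ multiplies $y$ by a power of $\zeta$, so that
$$
w'^{\,\eps(\sigma)}=w^{\eps(\sigma)}
\bigl(1+\eps(\sigma)\kappa y+O(\eta|\kappa y|)\bigr).
$$
Since $|\eps(\sigma)-\tilde\eps(\sigma)|\leq|p|\leq\eta$, Lemma
\ref{average.lem} applies to $w'$ with $r=\eta|\kappa y|$.
\end{proof}

\begin{lem}\label{normal.lem}
A Kummer element $z$ with $\gamma(z)\neq0$ has a partner $w$ of one of
the following types:
\begin{enumerate}
\item[(a)] $H'=H$, and $\gamma(z),\gamma(w)$ is a basis of $V$;
\item[(b)] $|w-1|<1$, and $\gamma(z),\gamma(w-1)$ is a basis of $V$.
\end{enumerate}
The type, and in type {\rm(b)} the class $\mu=\gamma(w-1)$, depend only
on $D$.
\end{lem}

\begin{proof}
Let $w$ be any partner. If $\Delta\neq1$, then
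$\gamma(w)=\eps(\sigma)\gamma(w)$ for all $\sigma$, and so
$\gamma(w)=0$. If $\Delta=1$, then either we are in type (a), or
multiplying $w$ by a power of $z$ makes $\gamma(w)=0$. Outside type (a)
we therefore have, after scaling, an eigenvector $w$ with $|w-1|<1$.

Extend $1,z,\dots,z^{p-1}$ to a basis of $D'$ consisting of elements of
distinct classes, and let $g\in L$ be the projection of $w$. Then $g$
is a $1$-unit and $\gamma(w-g)\notin\Fp\gamma(z)$. Replacing $w$ by
$wg^{-1}$, we obtain $\gamma(w-1)\notin\Fp\gamma(z)$. Lemma
\ref{average.lem} applies with $r=|w-1|$, and gives a partner $wg'$
with $g'\in U_r$. The classes of $L$ lie in $\Fp\gamma(z)$, so
$|g'-1|<r$. Hence $wg'$ is of type (b).

For the last assertion let $\|{\tr}\|$ be the maximum of
$|\tr d|/|d|$ on $D'^\times$. In type (a) the monomials $z^iw^j$ form
an orthogonal basis, and $\|{\tr}\|=1$. In type (b) the monomials
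$z^i(w-1)^j$ with $0\leq i,j<p$ form an orthogonal basis, and
\begin{equation}\label{trace.equ}
\tr\bigl((w-1)^j\bigr)=(-1)^j,\qquad
\tr\bigl(z^i(w-1)^j\bigr)=0\quad\text{if }p\nmid i .
\end{equation}
Hence $\|{\tr}\|=|w-1|^{1-p}>1$, and this maximum is attained exactly
at the elements of class $-\gamma(w-1)$.
\end{proof}

\subsection{The totally ramified case}

Let $z,z'$ be Kummer elements of $D$. We show that finitely many moves
take $z$ arbitrarily close to $z'$, after a preliminary move on $z'$.
By Lemma \ref{first-move.lem} we may assume that $\gamma(z)$ and
$\gamma(z')$ are nonzero. We start with the leading terms.

\begin{lem}\label{leading.lem}
Finitely many moves take $z$ to an element $z_0$ with
$|z_0^{-1}z'-1|<1$.
\end{lem}

\begin{proof}
Since $\ovl D=\ovl H$ and multiplication by a scalar is a move, it
suffices to reach the class $\gamma(z')$. Let $w$ be as in Lemma
\ref{normal.lem}.

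In type (a) we can replace the pair $(z,w)$ by $(zw,w)$ or by $(z,wz)$.
These operations generate $\mathrm{SL}_2(\Fp)$, which is transitive on
the nonzero elements of $V$.

In type (b), Lemma \ref{normal.lem} applied to $z'$ shows that
$\gamma(z')=a\gamma(z)+b\mu$ with $a\neq0$. As the value group is
dense, there is $c\in H$ with $|w-1|<|\kappa cz|<1$. Lemma
\ref{perturb.lem} gives a partner $w_1$ with
$\gamma(w_1-1)=\gamma(z)$. The classes of $E_{w_1}$ form the line
$\Fp\gamma(z)$, so one move takes $z$ to an element of class
$a\gamma(z)$. This element has a partner $w_2$ of type (b). The classes
of $E_{w_2}$ form the line $\Fp\mu$, and a second move reaches
$\gamma(z')$.
\end{proof}

\begin{lem}\label{newton.lem}
For every $r>0$, finitely many moves take $z_0$ to an element $z$ with
$|z^{-1}z'-1|<r$.
\end{lem}

\begin{proof}
Let $w_0$ be a partner of $z_0$ as in Lemma \ref{normal.lem}. We first
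treat type (b).

{\it Step 1: coordinates.} For a partner $w$ of a Kummer element put
$$
u(w)=\frac1{|\Delta|}\sum_{\sigma\in\Delta}
\sigma\Bigl(\frac{w-1}{\kappa}\Bigr)\ \in E_w .
$$
Put $u_0=u(w_0)$ and $h=w_0-1$. Writing
$\sigma(w_0)=c_\sigma w_0^{\eps(\sigma)}$ with a $1$-unit
$c_\sigma\in H'$, we have
$$
\sigma(h)=(c_\sigma-1)+c_\sigma\eps(\sigma)h+O(|h|^2).
$$
Since $|\sigma(h)|=|h|$ and $\gamma(h)\neq0$, it follows that
$|c_\sigma-1|<|h|$. Hence $|\sigma(h)-\tilde\eps(\sigma)h|<|h|$, and so
$|\kappa u_0-h|<|h|$. In particular the monomials $z_0^iu_0^j$, for
$0\leq i,j<p$, form an orthogonal $H$-basis of $D$. Call such a
monomial {\it allowed} if $i=0$ or $j\leq p-2$.

Fix $\theta<1$ such that
$$
\theta\geq\max(\theta_1,|h|,|\zeta-1|),\qquad
|\kappa u_0-h|\leq\theta|h|,\qquad |z_0^{-1}z'-1|\leq\theta^3 .
$$
Call a pair $(z,w)$ {\it admissible} if $z$ is obtained from $z_0$ by
moves, $w$ is a partner of $z$, and
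$$
|z-z_0|\leq\theta|z_0|,\qquad |w-w_0|\leq\theta|h| .
$$
For such a pair, $|u(w)-u_0|\leq\theta|u_0|$.

{\it Step 2: producing an allowed monomial.} Let $(z,w)$ be admissible,
and let $\delta=az_0^iu_0^j$ be a nonzero $H$-multiple of an allowed
monomial, with $|\delta|\leq\theta^3$. We claim that there is an
admissible pair whose first entry is
\begin{equation}\label{produce.equ}
z\bigl(1+\delta+O(\theta|\delta|)\bigr).
\end{equation}
Put $u=u(w)$. If $i=0$, the pair $(z(1+au^j),w)$ will do.

Suppose $i\neq0$, so that $j+1$ is prime to $p$. By density, choose
$b\in H$ with $\theta^2|u_0|\leq|bz_0^i|\leq\theta|u_0|$, and put
$c=a/((j+1)b)$. Then $|cu^{j+1}|\leq|\delta|/\theta^2\leq\theta$, so
$$
z_1=z(1+cu^{j+1})^{-1}
$$
gives an admissible pair $(z_1,w)$. Apply Lemma \ref{perturb.lem} to
this pair and to $y=bz_1^i$. We obtain an admissible pair $(z_1,w_1)$.
Since $y$ is $\Delta$-invariant, $u_1=u(w_1)$ satisfies
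$u_1=u+y+O(\theta|y|)$. By \eqref{comm.equ} and $|y|\leq\theta|u|$,
$$
c(u_1^{j+1}-u^{j+1})=(j+1)cb\,z_0^iu_0^j+O(\theta|\delta|)
=\delta+O(\theta|\delta|).
$$
The move
$$
z_2=z_1(1+cu_1^{j+1})
=z\Bigl(1+(1+cu^{j+1})^{-1}c\,(u_1^{j+1}-u^{j+1})\Bigr)
$$
thus gives an admissible pair $(z_2,w_1)$ satisfying
\eqref{produce.equ}.

{\it Step 3: only allowed monomials are needed.} Let $(z,w)$ be
admissible, and suppose that $z'=z(1+\delta)$ with
$0<|\delta|\leq\theta^3$. Write $\delta=\sum a_{ij}z_0^iu_0^j$. Each
term has absolute value at most $|\delta|$. Let $1\leq l\leq p-1$, and
put $B=\theta\,|\delta|\,\|{\tr}\|\,|z_0|^l$. Both $z$ and $z'$ satisfy
\eqref{kummer.equ}. Expanding $\tr(z'^l)$ therefore gives
$$
l\tr(z^l\delta)=O\bigl(|\delta|^2\,\|{\tr}\|\,|z_0|^l\bigr)=O(B).
$$
Replacing $z$ by $z_0$, and $u_0$ by $h/\kappa$, changes the left side
by $O(B)$. By \eqref{trace.equ} we conclude that
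$$
z_0^p\sum_{j=0}^{p-1}a_{p-l,j}\,(-\kappa)^{-j}=O(B).
$$
The $j$-th term on the left has absolute value
$|a_{p-l,j}z_0^{p-l}u_0^j|\,|z_0|^l\,|h|^{-j}$. As
$\|{\tr}\|=|h|^{1-p}$ and $|h|\leq\theta$, the terms with $j\leq p-2$
are $O(B)$. Hence so is the last term, which means that
$$
|a_{p-l,p-1}\,z_0^{p-l}u_0^{p-1}|\leq\theta|\delta| .
$$
Thus $\delta$ is the sum of its allowed terms, up to
$O(\theta|\delta|)$.

Apply Step 2 to these terms one after the other. We obtain an
admissible pair with first entry $z(1+\delta+O(\theta|\delta|))$. This
multiplies the distance $|z^{-1}z'-1|$ by at most $\theta$, and
iteration proves the lemma in type (b).

{\it Step 4: type} (a). Here we use the orthogonal basis $z_0^iw_0^j$,
and call a monomial allowed if $i=0$ or $j\neq0$. Choose $\theta<1$
with $|z_0^{-1}z'-1|\leq\theta$. A pair is admissible under the same
conditions as before, with $|w_0|$ in place of $|h|$.

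Let $(z,w)$ be admissible and $\delta=az_0^iw_0^j$, with
$|\delta|\leq\theta$. If $i=j=0$, multiply $z$ by $1+a$. If $j\neq0$,
choose $l$ with $lj\equiv i$ modulo $p$. Then $wz^l$ is a partner of
$z$, and $z^iw^j\in H(wz^l)$. Hence $z_2=z(1+az^iw^j)$ is obtained by a
move. The pair $(z_2,wz^lz_2^{-l})$ is admissible and satisfies
\eqref{produce.equ}.

If $z'=z(1+\delta)$ with $\delta=\sum a_{ij}z_0^iw_0^j$, the expansion
in Step 3 gives $z_0^pa_{p-l,0}=O(\theta|\delta|\,|z_0|^l)$ for
$1\leq l\leq p-1$. So again $\delta$ is the sum of its allowed terms up
to $O(\theta|\delta|)$, and we conclude as before.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{connect.prop}]
Take $r$ small in Lemma \ref{newton.lem}. Then
$z'^p/z^p=\Nrd(z^{-1}z')$ is so close to $1$ that it is a $p$-th power
in $H$. Hence the two given slots are connected.
\end{proof}

\section{Division algebras over curves}

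Let $K$ and $F$ be as in Theorem \ref{main.thm}, and let $k$ be the
residue field of $K$. Let $C$ be the smooth projective $K$-curve with
function field $F$.

\subsection{The analytic curve}

Let $X$ be the Berkovich analytification of $C$. It is a compact,
locally connected Hausdorff space. Let $\cM$ be its sheaf of
meromorphic functions. We use the following standard facts.

First, $\cM(X)=F$, and every vector bundle on $X$ is algebraic
\cite[\S\S3.4, 3.6]{Be1}. For a connected open set $U$, the ring
$\cM(U)$ is a field which embeds in the stalk $\cM_x$ at each $x\in U$.

Second, each $\cM_x$ is Henselian for a valuation extending that of $K$
\cite[Theorems 2.1.5, 2.3.3]{Be2}. If $x$ is not a closed point of $C$,
it is a real valuation of $F$. The local ring $\cO_x$ is then equal to
$\cM_x$, and $F$ is dense in it. If $x$ is a closed point of $C$, we
compose the discrete valuation of $\cM_x$ with the valuation of its
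residue field, which is finite over $K$. In all cases the residue field
has transcendence degree at most one over the perfect field $k$, so
that Proposition \ref{exist.prop} applies to $\cM_x$.

Third, consider a regular projective model of $C$ whose reduced special
fiber has strict normal crossings. Its dual graph embeds in $X$ as a
{\it skeleton} $\Sigma$, and there is a continuous retraction
$\rho\colon X\to\Sigma$, see \cite[\S3.1]{MN}. An edge corresponds to a
node $q$ with local equations $t_1,t_2$ for the two branches. Its
points are the valuations that are monomial in $t_1,t_2$. Call such a
point $x$ {\it irrational} if $v_x(t_1)/v_x(t_2)\notin\Q$. The value
group is then $\Z v_x(t_1)+\Z v_x(t_2)$, the residue field is the
finite extension $k(q)$ of $k$, and $\rho^{-1}(x)=\{x\}$. By
compactness, the sets $\rho^{-1}(J)$, for open intervals $J\ni x$, form
a basis of neighborhoods of $x$.

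Finally, every open cover of $X$ is refined by the inverse image of an
open cover of some skeleton. Indeed, the topology of $X$ is generated
by the functions $|g|$, $g\in F^\times$, truncated above and below at
elements of $|K^\times|$. On a sufficiently blown up model such a
function is given by a vertical divisor, and then it factors through
$\rho$.

\subsection{Patching}

A {\it cutting} of $\Sigma$ is a finite set $S$ of irrational points
such that the two sides of each $x\in S$ lie in different components
$Q_x^-$ and $Q_x^+$ of $\Sigma\setminus S$. We call these components
{\it pieces}. For a piece $Q$ let $\cM(Q)$ be the ring of functions
meromorphic in a neighborhood of $\rho^{-1}(\ovl Q)$. Elements of the
rings $\cM(Q)$ whose germs agree at every $x\in S$ glue to an element
of $F$.

The next two lemmas are known, see \cite{HHK,Meh}. We include the short
proofs.

\begin{lem}\label{patch.lem}
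Given $g_x\in\GL_n(\cM_x)$ for $x\in S$, there are
$g_Q\in\GL_n(\cM(Q))$ such that $g_{Q_x^+}=g_{Q_x^-}\,g_x$ in
$\GL_n(\cM_x)$ for all $x\in S$.
\end{lem}

\begin{proof}
Choose small disjoint open intervals $J_x\ni x$ such that $g_x$ is
holomorphic and invertible on $\rho^{-1}(J_x)$. Enlarge each piece by
the adjacent intervals. The inverse images of the enlarged pieces form
an open cover of $X$ without triple intersections, and the $g_x$ define
a vector bundle. This bundle is algebraic, so it has a basis of
meromorphic sections. The basis is given by matrices $b_Q$ with
$b_{Q_x^-}=g_xb_{Q_x^+}$. Take $g_Q=b_Q^{-1}$.
\end{proof}

\begin{lem}\label{hasse.lem}
A central simple $F$-algebra $B$ which is split over every $\cM_x$ is
split.
\end{lem}

\begin{proof}
Let $n$ be the degree of $B$. Local splittings extend to neighborhoods.
For a fine enough cutting of a suitable skeleton we thus have
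$F$-algebra maps $\phi_Q\colon B\to M_n(\cM(Q))$. By the
Skolem--Noether theorem, $\phi_{Q_x^-}=g_x\phi_{Q_x^+}g_x^{-1}$ for
some $g_x\in\GL_n(\cM_x)$. With $g_Q$ as in Lemma \ref{patch.lem}, the
maps $g_Q\phi_Qg_Q^{-1}$ glue to a map $B\to M_n(F)$.
\end{proof}

\subsection{Choosing the cuts}

Fix a central division $F$-algebra $D$ of degree $p$, and put
$D_x=D\otimes_F\cM_x$. Call an irrational point $x$ {\it good} if $D_x$
is split, inertially split, or a totally ramified division algebra. At
a good point any two slots are connected, by Proposition
\ref{connect.prop}.

\begin{lem}\label{good.lem}
Every nonempty open interval of an edge of $\Sigma$ contains a good
point.
\end{lem}

\begin{proof}
Blowing up nodes subdivides $\Sigma$ arbitrarily finely. We may
therefore assume that the interval contains a whole edge, with node $q$
and parameters $t_1,t_2$. For $\lambda>0$ let $v_\lambda$ be the
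monomial valuation with $v_\lambda(t_1)=1$ and
$v_\lambda(t_2)=\lambda$. Let $v_0\colon F^\times\to\Z^2$ be the
composite of the $t_1$-adic valuation with the $t_2$-adic valuation of
its residue field.

Any $g\in F^\times$ is a power of $t_1$ times a quotient of two
elements of the form $t_2^n\cdot(\text{unit})+t_1g'$, with $g'$ regular
at $q$. Hence
\begin{equation}\label{small.equ}
v_0(g)=(a,b)\quad\Longrightarrow\quad
v_\lambda(g)=a+b\lambda\ \text{ for all small }\lambda .
\end{equation}
Moreover, if $(a,b)=0$, then the residues of $g$ in $k(q)$ for $v_0$
and for $v_\lambda$ agree. Let $F^h$ be the Henselization of $F$ at
$v_0$, and put $D^h=D\otimes_FF^h$.

Suppose that $D^h$ is split by an unramified extension of $F^h$. The
strict Henselization is a limit of localized standard \'etale algebras.
Hence $D$ is split by a field $F[T]/(R)$, where $R$ is a monic
irreducible $v_0$-integral polynomial whose reduction has a simple
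root. For small irrational $\lambda$, the polynomial $R$ is
$v_\lambda$-integral with the same reduction. At the corresponding
point $x$ it therefore has a root in an unramified extension of
$\cM_x$, and $x$ is good.

Otherwise $D^h$ is a division algebra with no unramified maximal
subfield. Each of the two steps of $v_0$ is given by an excellent
Henselian discrete valuation ring. Over the fraction field of such a
ring all finite-dimensional division algebras are defectless, so $D^h$
is defectless. Its residue algebra has $p$-power dimension over the
perfect field $k(q)$, and is thus a separable field extension of
$k(q)$. This extension is trivial, for otherwise it would lift to an
unramified maximal subfield. Hence $D^h$ is totally ramified.

By Morandi's theorem \cite{Mo}, $v_0$ extends to $D$ with the same
value group as on $D^h$. So there are $d_1,d_2\in D$ such that
$v_0(\Nrd d_1)$ and $v_0(\Nrd d_2)$ are independent in $\Z^2/p\Z^2$. By
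\eqref{small.equ}, for small irrational $\lambda$ their values are
independent modulo $p$ in $\Z+\Z\lambda$. At the corresponding point
$x$, the algebra $D_x$ is either split or totally ramified.
\end{proof}

\begin{lem}\label{spread.lem}
Let $x$ be irrational and let $P\in\cM_x[T]$ be a link for $D_x$. There
is a connected open neighborhood $U$ of $x$ with $P\in\cM(U)[T]$, such
that every nonzero value $P(\tau)$, $\tau\in F$, is a slot of $D_y$ for
all $y\in U$. The same holds for $T^pP(1/T)$.
\end{lem}

\begin{proof}
Choose $U$ so that the data defining the link, and the equality
$[D]=(\chi,f)$ or the splitting of $D$, are defined over $\cM(U)$. For
(L3) there is nothing more to prove. For (L1) we have
$[D]=(\chi,P(\tau))$ over $\cM(U)$.

For (L2), the residue field of $\cM_x$ is finite over $k$. Hence $\chi$
is killed by the compositum with a finite unramified extension of $K$,
and after shrinking $U$ this holds over $\cM(U)$. Then $\chi$ is
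unramified over every $\cM_y$, $y\in U$, and Lemma
\ref{tame-family.lem} applies. The last assertion follows, since the
nonzero values of $T^pP(1/T)$ are, up to $p$-th powers, values of $P$
or its leading coefficient.
\end{proof}

\subsection{Proof of Theorem \ref{main.thm}}

By Lemma \ref{albert.lem}, the theorem follows from the case $n=0$ of
the next proposition.

\begin{prop}\label{global.prop}
Let $y_1,\dots,y_n$ be distinct points of $X$, and let $f_i$ be a slot
of $D_{y_i}$. Then $D$ has a slot $f\in F^\times$ with
$f\in f_i\,\cM_{y_i}^{\times p}$ for all $i$.
\end{prop}

\begin{proof}
By Proposition \ref{exist.prop}, every $D_y$ has a slot. At $y_i$ we
take the given one. By Lemma \ref{albert.lem} each of these slots
extends to a connected neighborhood of $y$, at every point of which it
is again a slot.

Choose a skeleton adapted to this open cover, on which the points
$\rho(y_i)$ are distinct. By Lemma \ref{good.lem} it has arbitrarily
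fine cuttings by good points avoiding the $\rho(y_i)$. We thus obtain a
cutting $S$ by good points, and for each piece $Q$ a function
$f_Q\in\cM(Q)$ which is a slot at every point where it is defined. We
may arrange that $f_Q=f_i$ on the piece containing $\rho(y_i)$.

We next make adjacent functions agree modulo $p$-th powers. Let
$x\in S$. By Proposition \ref{connect.prop} there are slots
$$
f_{Q_x^-}=g_0,\ g_1,\ \dots,\ g_m=f_{Q_x^+}
$$
of $D_x$ and polynomials $P_1,\dots,P_m$ of degree $p$, each a link or
the reverse of a link, such that $P_l$ has constant coefficient
$g_{l-1}$ and leading coefficient $g_l$. Choose an open interval
$J\ni x$ so small that Lemma \ref{spread.lem} holds for all the $P_l$
on a neighborhood of $\rho^{-1}(J)$, and that both $f_{Q_x^\pm}$ are
slots there. We also require that $J$ avoid the $\rho(y_i)$, and that
the intervals for different $x$ be disjoint.

Choose irrational points $x_0,\dots,x_m$ in $J$, in this order from the
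side of $Q_x^-$ to the side of $Q_x^+$. By weak approximation there is
$\tau_l\in F$ which is as small as we like at $x_{l-1}$ and as large as
we like at $x_l$. Then $P_l(\tau_l)/g_{l-1}$ is close to $1$ at
$x_{l-1}$, and $P_l(\tau_l)/(\tau_l^pg_l)$ is close to $1$ at $x_l$.
These quotients are therefore $p$-th powers in the respective stalks.
Replace the cut $x$ by $x_0,\dots,x_m$, and assign the function
$P_l(\tau_l)$ to the new piece between $x_{l-1}$ and $x_l$. By Lemma
\ref{spread.lem} it is a slot at every point above $J$.

Having done this for all $x$, we have a cutting such that
$f_{Q_x^+}=f_{Q_x^-}h_x^p$ at each cut $x$, with $h_x\in\cM_x^\times$.
Lemma \ref{patch.lem} gives $h_Q\in\cM(Q)^\times$ with
$h_{Q_x^+}=h_{Q_x^-}h_x$. The functions $f_Qh_Q^{-p}$ glue to an
element $f\in F^\times$. It is a slot of $D_y$ for every $y\in X$, and
it has the prescribed classes at the $y_i$.

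Finally, let $F'$ be generated over $F$ by a $p$-th root of $f$, and
let $X'$ be the corresponding analytic curve. The stalk at any point of
$X'$ contains some $\cM_y$ and a $p$-th root of $f$, and so it splits
$D$. By Lemma \ref{hasse.lem}, applied to $X'$, the field $F'$ splits
$D$. Hence $f$ is a slot of $D$.
\end{proof}

\subsection{Consequences}\label{conseq.sec}

\begin{proof}[Proof of Corollary \ref{main.cor}]
A division algebra of squarefree degree is a tensor product of division
algebras of distinct prime degrees. The factor of degree $p$ is cyclic
by Theorem \ref{main.thm}, and the other factors are cyclic by
\cite{Sa}. The compositum of cyclic maximal subfields of the factors is
a cyclic maximal subfield.
\end{proof}

Proposition \ref{global.prop} also gives a theorem of Grunwald--Wang
type for cyclic presentations.

\begin{thm}\label{GW.thm}
Let $F$ be as in Theorem \ref{main.thm}, with $p$ odd, and let $D$ be a
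central division $F$-algebra of degree $p$. Let $F_1,\dots,F_n$ be the
completions of $F$ at distinct real valuations extending that of $K$,
and suppose that $[D\otimes_FF_i]=(\chi_i,f_i)$. Then $[D]=(\chi,f)$
for a pair $(\chi,f)$ such that $\chi$ restricts to $\chi_i$ and
$f\in f_iF_i^{\times p}$ for all $i$.
\end{thm}

\begin{proof}
The valuations are points $y_i\in X$, and the Henselian field
$\cM_{y_i}$ has the same absolute Galois group as its completion $F_i$.
By Proposition \ref{global.prop} and Lemma \ref{albert.lem} we can
write $[D]=(\chi_0,f)$ with $f$ as required. Then
$(\chi_i-\chi_0,f)=0$ over $F_i$.

Put $F'=F(\zeta)$. At each completion $F'_w$ above $F_i$, the character
$\chi_i-\chi_0$ is given by an element $c_w$ which is a norm from
$F'_w[T]/(T^p-f)$. By weak approximation there is a norm
$c\in F'^\times$ from $F'[T]/(T^p-f)$ which agrees with every $c_w$
modulo $p$-th powers. Let $\psi$ be $[F':F]^{-1}$ times the
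corestriction of the character defined by $c$. Then $(\psi,f)=0$, and
$\psi$ restricts to $\chi_i-\chi_0$ over $F_i$. Take
$\chi=\chi_0+\psi$.
\end{proof}

Merkurjev \cite{Me} proved that for any field the $p$-torsion of the
Brauer group is generated by algebras of degree $p$. Whether it is
generated by cyclic ones is another question of Albert
\cite[\S3]{ABGV}. Theorem \ref{main.thm} gives:

\begin{cor}
For $F$ as in Theorem \ref{main.thm}, the $p$-torsion subgroup of
$\Br(F)$ is generated by cyclic algebras of degree $p$.
\end{cor}

We end by returning to the criterion of \cite{HNW}, which says that a
tame division algebra over a Henselian field is a crossed product if
and only if its residue algebra has a maximal subfield Galois over the
residue field.

\begin{cor}
Let $H$ be a Henselian field whose residue field is the function field
of a $p$-adic curve. Then every central division $H$-algebra of
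squarefree degree is cyclic.
\end{cor}

\begin{proof}
We may assume that the algebra $D$ has prime degree $\ell$. It is tame,
since $\ovl H$ has characteristic $0$. If $\ovl D$ is commutative, it
is a Galois extension of $\ovl H$. Otherwise it is central of degree
$\ell$ over $\ovl H$, and is cyclic by Corollary \ref{main.cor}. In
both cases $D$ is a crossed product by \cite[Theorem 1.1]{HNW}, and
hence is cyclic.
\end{proof}

\begin{rem}
The perfectness of $k$ is used already in the local step. If
$[\ovl H:\ovl H^p]\geq p^2$, the residues of $x$ and $y$ in the proof
of Proposition \ref{exist.prop} may be $p$-independent, and the
reduction to \eqref{units.equ} fails. We do not know whether $D$ is
cyclic in that case.
\end{rem}

\end{document}
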